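\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\begin{document}

\title[Branched Clifford tori]{Branched Clifford tori and closed
nonpositively curved submanifolds of least codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $n$-manifold of nonpositive sectional curvature has no isometric
immersion into $\R^{2n-1}$. The standard examples in $\R^{2n}$ are products
of circles and surfaces, and for $n\geq3$ they all contain flat tori. We
show that flats are not forced in this extremal dimension: for every
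$n\geq2$ there is a closed immersed $n$-dimensional submanifold of $\R^{2n}$
with nonpositive curvature operator and word-hyperbolic fundamental group.

The examples are branched covers of the Clifford torus. We prove that a
branch point can be resolved inside the four coordinates belonging to two
circle factors, without creating positive curvature. The resolutions can
therefore be carried out simultaneously along branch loci which cross.
\end{abstract}

\keywords{Nonpositive curvature; Isometric immersions; Clifford torus;
Branched covers; Hyperbolic groups}
\subjclass[2020]{Primary 53C40, 53C42; Secondary 20F67, 57M12}

\maketitle

\section{Introduction}
This paper concerns closed submanifolds of Euclidean space which have
nonpositive sectional curvature and the least codimension that this
condition allows. We show, in every dimension, that such a submanifold can
have the large-scale geometry of a negatively curved manifold.

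\subsection{Background}
If a closed $n$-manifold of nonpositive sectional curvature is isometrically
immersed in $\R^d$, then $d\geq2n$. This is due to Tompkins \cite{tompkins}
in the flat case, and to Chern and Kuiper \cite{chernkuiper} and Otsuki
\cite{otsuki} in general. Equality holds for the \emph{Clifford torus}
\[
(x_1,\dots,x_n)\longmapsto(e^{ix_1},\dots,e^{ix_n})\in\C^n=\R^{2n}.
\]
Chern asked whether a closed surface in $\R^4$ can have negative curvature
\cite[Problem 12]{hirzebruch}. Rozendorn \cite{rozendorn} constructed one;
see \cite{kotschick} for the history. A recent preprint of OpenAI
\cite{openai} shows that every closed Riemannian surface has a smooth
isometric immersion into $\R^4$.

In higher dimensions, Guimar\~aes \cite{guimaraes} has recently immersed
hyperbolic $n$-space isometrically in $\R^{2n}$. This does not give a closed
submanifold. For $n\geq3$, the closed nonpositively curved submanifolds of
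$\R^{2n}$ that we know from the literature are flat, or are products of flat
submanifolds and surfaces. Closed hyperbolic manifolds can be placed in
Euclidean space by the general theorems of Nash, Gromov and G\"unther
\cite{nash,pdr,guenther}, but these require an ambient dimension at least
quadratic in $n$. In small codimension a product structure is sometimes
unavoidable. Florit and Zheng \cite{floritzheng} proved that a nonpositively
curved submanifold of codimension $p$, whose relative nullity has the least
possible value $n-2p$, is locally a product of $p$ hypersurfaces on an open
dense set.

\subsection{Problem Statement}
The fundamental group of a closed nonpositively curved manifold is
word-hyperbolic exactly when the universal cover contains no flat plane
\cite[III.H.1.5]{bh}. Reading negative curvature in this sense, Chern's
question takes the following form in higher dimensions.

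\begin{problem}\label{problem}
Let $n\geq3$. Is there a closed immersed $n$-dimensional submanifold of
$\R^{2n}$, of nonpositive sectional curvature, whose fundamental group is
word-hyperbolic?
\end{problem}

\subsection{Approach}
The second fundamental form of the Clifford torus is diagonal, and each
coordinate direction has its own plane in $\R^{2n}$. A modification which
involves only two coordinates, and which takes place in their two planes,
therefore preserves the local product structure. The same use of four
coordinates at a time appears in \cite{guimaraes}, where it serves to change
the winding number of one circle. We use it to resolve branching along
subtori on which two coordinates are constant. The manifolds to which this
applies are called \emph{branched tori} (Definition \ref{def:bt}).

We then need branched tori without flats. Gromov \cite[\S4.4]{gromov}
proposed ramified covers of tori as a source of hyperbolic groups. Bestvina
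observed that the higher-dimensional example proposed there contains flats,
and Brady \cite{brady} carried out the idea for products of three graphs.
The difficulty is that a flat can be reflected back and forth between two
branch loci. We treat one pair of coordinates at a time, and make each new
branch locus very sparse compared with the earlier ones. The Lov\'asz local
lemma shows that a sparse locus can still meet all the flats that it has to
meet. The finite covers needed for this are controlled by a form of the
specialness condition of Haglund and Wise \cite{hw}.

\subsection{Results}
In Sections \ref{sec:bt} and \ref{sec:cap} we prove the following.

\begin{theorem}\label{thm:immersion}
Every $n$-dimensional branched torus has a smooth immersion into $\R^{2n}$
whose induced metric is locally a Riemannian product of lines and
nonpositively curved surfaces. In particular, its curvature operator is
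nonpositive.
\end{theorem}

In Sections \ref{sec:cubes} and \ref{sec:induction} we construct the
branched tori needed to answer Problem \ref{problem}.

\begin{theorem}\label{thm:main}
For every $n\geq2$ there is a closed connected $n$-manifold $M$, with
word-hyperbolic fundamental group, and a smooth immersion $M\to\R^{2n}$
whose induced metric has nonpositive curvature operator.
\end{theorem}

By the theorem of Chern, Kuiper and Otsuki, the dimension $2n$ cannot be
lowered for any $n$.

\subsection{Concluding Remarks}
Our metrics are flat on an open set. We do not obtain strictly negative
sectional curvature, which is the other natural reading of Chern's question
in higher dimensions. We also do not claim that the immersions are
embeddings.

\section{Branched Tori}\label{sec:bt}
Let $T=(\R/2\pi\Z)^n$. By a \emph{pair} we mean a subset $P=\{k,l\}$ of
$\{1,\dots,n\}$ with $k<l$. We identify $\C$ with $\R^2$.

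\begin{definition}\label{def:bt}
A \emph{branched torus} is a closed connected smooth $n$-manifold $X$,
together with a smooth map $\xi=(\xi_1,\dots,\xi_n):X\to T$, a number $r>0$
and, for each pair $P$, a possibly empty open set $U_P\subset X$ and a
smooth function $z_P:U_P\to\C$, subject to the following conditions.
\begin{enumerate}
\item[(B1)] If $P\neq P'$ and $P\cap P'\neq\emptyset$, then
$U_P\cap U_{P'}=\emptyset$.
\item[(B2)] For $P=\{k,l\}$ we have $(\xi_k,\xi_l)=a_P+z_P^2$ on $U_P$,
where $a_P:U_P\to(\R/2\pi\Z)^2$ is locally constant. The set
$\{|z_P|^2\leq r\}$ is compact.
\item[(B3)] Near each point $x$, a coordinate system is formed by the
functions $z_P$ with $x\in U_P$, together with the $\xi_j$ whose index
belongs to none of these pairs.
\end{enumerate}
\end{definition}

A connected finite cover of a branched torus is again a branched torus.

For $w=w_1+iw_2$, write $c(w)=(e^{iw_1},e^{iw_2})\in\C^2$. The map
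$z\mapsto c(z^2)$ has a branch point at the origin. In the next section we
resolve it.

\begin{proposition}\label{prop:cap}
For every $r>0$ there is a smooth immersion
$\Phi=(\Phi_1,\Phi_2):\C\to\C^2$, of nonpositive Gauss curvature, such that
$\Phi(z)=c(z^2)$ whenever $|z|^2\geq r$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:immersion}]
Define $F=(F_1,\dots,F_n):X\to\C^n$ as follows. On $U_P$, where $P=\{k,l\}$
and $a_P=(a_k,a_l)$, put
\[
F_k=e^{ia_k}\Phi_1(z_P),\qquad F_l=e^{ia_l}\Phi_2(z_P).
\]
At points lying in no $U_P$ with $j\in P$, put $F_j=e^{i\xi_j}$. This is
unambiguous by (B1). By (B2), the two kinds of formula agree outside a
compact subset of $U_P$, so $F$ is smooth. In the coordinates (B3), and up
to an isometry of $\C^n$, the map $F$ is a product of copies of $\Phi$ and
of the unit circle. It is therefore an immersion, and its metric has the
stated form.
\end{proof}

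\section{Resolution of a Branch Point}\label{sec:cap}
We build $\Phi$ from the outside inwards. A radial dilation first makes the
surface resemble the graph of a logarithm. On a much smaller scale we then
pass from that graph to a complex curve.

\subsection{The Outer Part}
Fix a smooth nonincreasing function $\tau:(0,\infty)\to[0,1]$, equal to $1$
on $(0,r/2]$ and to $0$ on $[r,\infty)$. For $0<\eps<1$ and $z\neq0$, set
\[
\rho(s)=\exp\Big(\eps\int_s^\infty\tau(\sigma)\,
\frac{\dd\sigma}{\sigma}\Big),\qquad
\Phi_\eps(z)=\rho(|w|)\,c(w),\qquad w=z^2.
\]

\begin{lemma}\label{lem:outer}
The map $\Phi_\eps$ is an immersion of $\C\setminus\{0\}$ with nonpositive
Gauss curvature. It equals $c(w)$ for $|w|\geq r$, and is a positive
constant multiple of $|w|^{-\eps}c(w)$ for $|w|\leq r/2$.
\end{lemma}

\begin{proof}
The last sentence is clear. Write $w=se^{i\theta}$. Since $|c|^2=2$,
$\langle c,\dd c\rangle=0$ and $|\dd c|^2=|\dd w|^2$, the induced metric is
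\[
(\rho^2+2\rho'^2)\,\dd s^2+(s\rho)^2\,\dd\theta^2.
\]
The derivative of $s\rho$ with respect to radial arclength is
\[
\frac{1-\eps\tau(s)}{\sqrt{1+2\eps^2\tau(s)^2/s^2}},
\]
which is nondecreasing in $s$. Thus $s\rho$ is a convex function of
arclength, and the curvature is nonpositive.
\end{proof}

\subsection{The Inner Model}
For a $\C$-valued function $B$ of $\omega=\omega_1+i\omega_2$, put
\[
\mathcal Q(B)=\langle B_{11},B_{22}\rangle-|B_{12}|^2,
\]
where subscripts denote partial derivatives and the inner product is real.
By the Gauss equation, the graph $(\omega,\lambda B(\omega))\subset\C^2$ has
curvature
\begin{equation}\label{eq:graph}
K=\lambda^2\big(\mathcal Q(B)+O(\lambda^2)\big)\qquad(\lambda\to0),
\end{equation}
uniformly for $B$ bounded in $C^2$.

\begin{lemma}\label{lem:model}
There are numbers $0<s_0<s_1$ and a smooth function $B:\C\to\C$ of a
variable $\zeta$ such that:
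\begin{enumerate}
\item[(i)] $B=-\log|\zeta^2|$ for $|\zeta|\geq s_1$;
\item[(ii)] $B=a\zeta+a_0$ for $|\zeta|\leq s_0$, with constants $a\neq0$
and $a_0$;
\item[(iii)] $\mathcal Q(B)<0$ for $\zeta\neq0$, where $B$ is regarded
locally as a function of $\omega=\zeta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega=e^{t+i\theta}$ and $\zeta=e^{(t+i\theta)/2}$. In these
coordinates,
\[
e^{4t}\mathcal Q(B)=\langle B_{tt}-B_t,\,B_{\theta\theta}+B_t\rangle
-|B_{t\theta}-B_\theta|^2.
\]
We take $B=\eta(t)+b(t)e^{i\theta/2}$ with $\eta$ and $b$ real. With
$u=\eta'$, this gives
\begin{align*}
e^{4t}\mathcal Q(B)={}&u(u'-u)+(b''-b')(b'-\tfrac14b)-\tfrac14(b'-b)^2\\
&+\big[(u'-u)(b'-\tfrac14b)+u(b''-b')\big]\cos\tfrac\theta2.
\end{align*}
For large $t$ let $\eta=-t$ and $b=0$, so that $e^{4t}\mathcal Q=-1$. As $t$
decreases, we make three successive smooth changes.

First keep $u=-1$ and change $b$ from $0$ to a constant $b_0>0$. If this is
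done with $b$ small in $C^2$, then $\mathcal Q$ stays negative.

Next keep $b=b_0$ and change $u$ from $-1$ to $0$, within $[-1,0]$. Here
\[
e^{4t}\mathcal Q\leq-u^2+\tfrac14|u|b_0-\tfrac14b_0^2
+(1+\tfrac14b_0)|u'|
\leq-\tfrac{15}{64}b_0^2+(1+\tfrac14b_0)|u'|,
\]
which is negative if $u$ changes slowly.

Finally keep $u=0$ and let $b'=\mu b$, where $\mu$ changes from $0$ to
$1/2$, within $[0,1/2]$ and with $|\mu'|\leq1/4$. Then $b>0$ and
\[
b^{-2}e^{4t}\mathcal Q
=\mu'(\mu-\tfrac14)-(1-\mu)(\mu^2-\tfrac12\mu+\tfrac14)
\leq\tfrac1{16}-\tfrac3{32}<0.
\]
After this change $\eta$ is constant and $b=ae^{t/2}$ with $a>0$, which
gives (ii).
\end{proof}

\subsection{Matching the Two Parts}
\begin{proof}[Proof of Proposition \ref{prop:cap}]
Put $\delta=\eps^{3/4}$, $z=\sqrt\delta\,\zeta$ and $\omega=\zeta^2$, so
that $w=\delta\omega$. Take $\eps$ so small that $9s_1^2\delta<r/2$. For
$0<|\zeta|\leq3s_1$, the map $\Phi_\eps$ is then a constant multiple of
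$|\omega|^{-\eps}c(\delta\omega)$. Because $\delta^2/\eps\to0$, we have, for
$j=1,2$,
\[
\frac{|\omega|^{-\eps}\sin\delta\omega_j}{\delta}\to\omega_j,\qquad
\frac{|\omega|^{-\eps}\cos\delta\omega_j-1}{\eps}\to-\log|\omega|
\]
as $\eps\to0$, with all derivatives, on compact subsets of
$\{\zeta\neq0\}$. Group the two sine coordinates into one copy of $\C$, and
the two cosine coordinates into another, rotated so that $(1,1)$ becomes
$\sqrt2$. After a similarity of $\R^4$, the map $\Phi_\eps$ takes the form
\[
\Psi_\eps=(A_\eps,\lambda B_\eps),\qquad
\lambda=\sqrt2\,\eps/\delta\to0,
\]
with $A_\eps\to\omega$ and $B_\eps\to-\log|\omega|$ in the same sense.

Let $\chi$ be a fixed smooth function, equal to $0$ for $|\zeta|\leq s_1$
and to $1$ for $|\zeta|\geq2s_1$. With $B$ from Lemma \ref{lem:model},
define
\[
\Psi=\chi\Psi_\eps+(1-\chi)(\zeta^2,\lambda B),\qquad|\zeta|\leq3s_1.
\]
For $|\zeta|\leq s_0$ this is an immersed complex curve. Its metric is
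$(4|\zeta|^2+\lambda^2|a|^2)|\dd\zeta|^2$, which has negative curvature. On
the annulus $s_0\leq|\zeta|\leq3s_1$ we have $\Psi=(A,\lambda\tilde B)$,
where $A\to\omega$ and $\tilde B\to B$ in $C^2$. For small $\eps$ it is
locally the graph of $\lambda\tilde B\circ A^{-1}$. By \eqref{eq:graph}, its
curvature satisfies $K/\lambda^2\to\mathcal Q(B)<0$ uniformly on the
annulus.

So $\Psi$ is a negatively curved immersion for small $\eps$, and it agrees
with $\Psi_\eps$ for $2s_1\leq|\zeta|\leq3s_1$. Undo the similarity and
extend by $\Phi_\eps$. By Lemma \ref{lem:outer}, the result is the required
map.
\end{proof}

\section{Cubical Branched Tori}\label{sec:cubes}
\subsection{Facts about Cube Complexes}
A \emph{hyperplane} of a cube complex will mean an equivalence class of
edges, for the relation generated by being opposite in a square. Two
hyperplanes \emph{cross} if they contain adjacent sides of a square. If all
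vertex links are flag complexes, the universal cover $\widetilde X$ is
CAT(0). A \emph{geodesic} in $\widetilde X$ will mean a shortest edge path.

An \emph{$R$-grid} is a map from the standard $R\times R$ square complex to
$\widetilde X$, which takes each square isomorphically to a square, and
whose bottom row and left column are geodesics. We use the following
standard facts about CAT(0) cube complexes. For the first two, see
\cite{sageev,hw}; for the third, see \cite{chepoi,genevois}.
\begin{enumerate}
\item[(F1)] An edge path is a geodesic if and only if its edges lie in
distinct hyperplanes. In particular, all rows and columns of a grid are
geodesics.
\item[(F2)] Suppose that the edges $e$ and $e'$ lie in a hyperplane $H$, and
that a geodesic $\gamma$ with no edge in $H$ joins a vertex of $e$ to a
vertex of $e'$. Then $\gamma$ is one side of a strip of squares whose rungs
lie in $H$, the first rung being $e$ and the last $e'$. If $\gamma$ has
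length zero, this means that $e=e'$.
\item[(F3)] If there is no $R$-grid for some $R$, then the $1$-skeleton is
Gromov hyperbolic.
\end{enumerate}

\subsection{Levels and Colours}
Enumerate the pairs as $P_1,\dots,P_N$, where $N=\binom n2$. Let
$h=2\pi/2^{N+2}$, and cubulate $T$ by the lattice $(h\Z)^n$. For
$1\leq m\leq N$, say that $jh\in\R/2\pi\Z$ has \emph{level $m$} if $j$ is an
odd multiple of $2^{N-m}$.

\begin{definition}\label{def:stage}
A branched torus $X$ is \emph{of stage $m$}, where $0\leq m\leq N$, if the
following conditions hold.
\begin{enumerate}
\item[(C1)] $X$ is a cube complex, and $\xi$ maps each cube isomorphically
onto a cube of $T$.
\item[(C2)] We have $r=h/4$, and $U_{P_i}=\emptyset$ for $i>m$. For
$i\leq m$, both components of $a_{P_i}$ have level $i$, and
$|z_{P_i}|^2<h/3$.
\item[(C3)] Two distinct edges with a common vertex lie in distinct
hyperplanes. If these hyperplanes cross, the two edges span a square at that
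vertex.
\end{enumerate}
\end{definition}

Note that (C2) implies (B1). Condition (C3) is a form of specialness
\cite{hw}. The torus $T$ is of stage $0$, and a connected finite cover of a
branched torus of stage $m$ is again of stage $m$.

An edge has \emph{colour} $j$ if $\xi$ maps it parallel to the $j$th axis.
All edges of a hyperplane have the same colour, and crossing hyperplanes
have different colours. The two colours of a square form a pair, which we
call its \emph{type}.

By (B3), the link of a vertex $x$ is a join. It has one $8$-cycle for each
$P$ with $x\in U_P$, whose vertices carry the two colours of $P$
alternately, and one two-point set for each remaining colour. Hence the
links are flag, and $\widetilde X$ is CAT(0).

\subsection{Separation of Hyperplanes}
The next lemma is a special case of the separability of hyperplane subgroups
in special complexes \cite{hw}. We give a direct proof, by the familiar
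device of iterated mod $2$ covers.

\begin{lemma}\label{lem:depth}
Let $X$ be of stage $m$, and let $d\geq2$. After replacing $X$ by a
connected finite cover, we may assume the following.
\begin{enumerate}
\item[($E_d$)] The edges of any geodesic of length at most $d$ in
$\widetilde X$ project into distinct hyperplanes of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property ($E_2$) follows from (C3). Assume ($E_d$). Counting modulo $2$ the
edges of a loop in each hyperplane gives a homomorphism from $\pi_1X$ to a
finite group. Let $X_1$ be the cover corresponding to its kernel.

Suppose that a geodesic $e_0e_1\cdots e_d$ has two edges in the same
hyperplane of $X_1$. By ($E_d$), these are $e_0$ and $e_d$. Let $H$ be their
hyperplane in $X$, and let $H_1$ be that of $e_1$. Again by ($E_d$), no
other edge of the geodesic lies in $H_1$. In $X_1$ there is a chain of
squares from $e_d$ to $e_0$. Along it, we can close up $e_1\cdots e_{d-1}$
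to a loop in $X_1$, using only edges whose hyperplanes in $X$ equal or cross
$H$. This loop has an even number of edges in $H_1$, so $H_1$ crosses $H$.

By (C3), $e_0$ and $e_1$ span a square. Replace them by its other two sides
$e_1'e_0'$. Then $e_0'e_2\cdots e_d$ is a geodesic of length $d$ with two
edges in $H$, contrary to ($E_d$). So $X_1$ satisfies ($E_{d+1}$).
\end{proof}

\section{Removing the Flats}\label{sec:induction}
\begin{proposition}\label{prop:induction}
For each $m=0,\dots,N$ there are a branched torus $X_m$ of stage $m$ and an
integer $R_m\geq1$ such that every $R_m$-grid in $\widetilde X_m$ contains a
square of type $P_i$ for some $i>m$.
\end{proposition}

For $m=0$, take $X_0=T$ and $R_0=1$. The rest of this section carries out
the inductive step. Let $1\leq m\leq N$, and write
\[
X=X_{m-1},\qquad R=R_{m-1},\qquad P_m=\{k,l\},\qquad D=3R.
\]
The inductive hypothesis concerns only the universal cover. By Lemma
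\ref{lem:depth}, we may therefore assume that $X$ satisfies ($E_{D+1}$).

\subsection{The Two Graphs}
Delete the edges of colour $k$ from the $1$-skeleton of $X$, and take the
components of what remains as the vertices of a finite graph $G_k$. The
edges of $G_k$ are the hyperplanes of colour $k$, each joining the two
components which contain the ends of its edges. Collapsing the other colours
gives a map $X\to G_k$ through which $\xi_k$ factors. Define $G_l$ in the
same way.

Put $q=2^{N-m+1}$. Consider a vertex of $X$ with $\xi_k\notin qh\Z$. By
(C2), it lies in no $U_P$ with $k\in P$. It therefore has exactly one edge
of colour $k$ along which $\xi_k$ increases, and one along which $\xi_k$
decreases. Both span a square with every edge of another colour at that
vertex. It follows that a vertex of $G_k$ with $\xi_k\notin qh\Z$ has
valence two, with one edge in each direction.

Consequently, along a path without backtracking in $G_k$ or in a cover of
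it, $\xi_k$ can reverse direction only at multiples of $qh$. So every $q$th
vertex of such a path has level $m$. The same holds for $G_l$.

\subsection{Choice of the Branch Locus}
Let $\hat G_k$ and $\hat G_l$ be finite covers of $G_k$ and $G_l$, and let
$V_k$ and $V_l$ be their sets of vertices of level $m$. On $V_k\times V_l$
we use the maximum of the two graph distances.

\begin{lemma}\label{lem:select}
There are an integer $\Lambda\geq D$, finite covers $\hat G_k$ and
$\hat G_l$ of girth greater than $2\Lambda$, and a set
$S\subset V_k\times V_l$, with the following properties.
\begin{enumerate}
\item[(i)] Distinct points of $S$ are at distance greater than $D$.
\item[(ii)] If $\alpha\subset\hat G_k$ and $\beta\subset\hat G_l$ are paths
of length $\Lambda$ without backtracking, then there is $(u,v)\in S$ such
that $u$ is an interior vertex of $\alpha$ and $v$ is an interior vertex of
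$\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta\geq2$ bound the valences of $G_k$ and $G_l$, and hence those of
their covers. The constants $c_i$ below are positive and depend only on
$\Delta$, $D$ and $q$. Free groups are residually finite, so for any
$\Lambda$ there are finite covers of girth greater than $2\Lambda$. In them,
paths of length at most $\Lambda$ without backtracking are shortest paths.

Mark each point of $V_k\times V_l$ independently with probability $1/2$. Let
$S$ consist of the marked points which have no other marked point within
distance $D$. Then (i) holds. Each point belongs to $S$ with probability at
least $c_1=2^{-\Delta^{2D+2}}$.

Fix $\alpha$ and $\beta$. For large $\Lambda$, each has at least
$c_2\Lambda$ interior vertices of level $m$ at mutual distances greater than
$2D$. The events that the resulting points of $V_k\times V_l$ lie in $S$
depend on disjoint sets of marks. Hence (ii) fails for $(\alpha,\beta)$ with
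probability at most
\[
p=(1-c_1)^{c_2^2\Lambda^2}\leq e^{-c_3\Lambda^2}.
\]
This event is independent of the family of all corresponding events for
which $\alpha'$ is more than $2D$ from $\alpha$, or $\beta'$ is more than
$2D$ from $\beta$. The number of remaining choices of $(\alpha',\beta')$ is
at most
\[
\nu=\big(\Delta^{2\Lambda+2D+1}\Delta^\Lambda\big)^2\leq e^{c_4\Lambda}.
\]
For large $\Lambda$ we have $ep(\nu+1)\leq1$. By the Lov\'asz local lemma
\cite{el}, in the form \cite[Corollary 5.1.2]{as}, there is then an outcome
in which none of these events occurs.
\end{proof}

Let $Y=\hat G_k\times\hat G_l$. Pull back the cover $Y\to G_k\times G_l$ to
$X$, and let $\hat X$ be a component of the result. It is a finite cover of
$X$, with a map
\[
\phi=(\phi_k,\phi_l):\hat X\to Y.
\]
We use the same letter for the composition of a map with a covering
projection or with $\varpi$ below. By ($E_{D+1}$), we have:
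\begin{enumerate}
\item[($*$)] The edges of colour $k$ of a geodesic of length at most $D+1$
in $\widetilde X$ have distinct images under $\phi_k$. The same holds for
$l$.
\end{enumerate}

\subsection{The Branched Cover}
Let $Q$ be the Heisenberg-type group
$\F_2^{V_k}\times\F_2^{V_l}\times\F_2$, with product
\[
(a,b,t)(a',b',t')
=\Big(a+a',\ b+b',\ t+t'+\sum_{(u,v)\in S}a_ub'_v\Big).
\]
The first two factors are elementary abelian subgroups $Q_k$ and $Q_l$, with
standard generators $g_u$ and $g'_v$. The element $\iota=(0,0,1)$ is
central, and $\iota\notin Q_kQ_l$. The commutator of $g_u$ and $g'_v$ is
$\iota$ if $(u,v)\in S$, and is trivial otherwise.

Cut $Y$ along the two-sided subcomplexes $\{u\}\times\hat G_l$ and
$\hat G_k\times\{v\}$, for all $u\in V_k$ and $v\in V_l$. Take one copy of
the result for each $g\in Q$. Reglue copy $g$ to copy $gg_u$ across
$\{u\}\times\hat G_l$, and to copy $gg'_v$ across $\hat G_k\times\{v\}$.
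This gives a finite square complex $Y'\to Y$ on which $Q$ acts from the
left. Each square of $Y'$ is labelled by an element of $Q$.

The map $Y'\to Y$ is a covering away from $S$. A vertex above $S$ will be
called a \emph{branch vertex}. Its link is an $8$-cycle, which doubly covers
the $4$-cycle below, and $\iota$ acts on this link as a half-turn. Call an
edge of $Y'$ \emph{horizontal} if it lies in the direction of $\hat G_k$,
and \emph{vertical} otherwise.

\begin{lemma}\label{lem:Y}
Let $e$ and $f$ be edges at a branch vertex of $Y'$.
\begin{enumerate}
\item[(i)] The edges $e$ and $\iota e$ lie in distinct hyperplanes.
\item[(ii)] If $e$ is horizontal, $f$ is vertical and their hyperplanes
cross, then $e$ and $f$ span a square.
\end{enumerate}
\end{lemma}

\begin{proof}
The labels of the squares along a hyperplane of horizontal edges lie in one
coset $gQ_l$. For vertical edges they lie in one coset $gQ_k$. As $\iota$
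belongs to neither subgroup, (i) follows.

If $e$ and $f$ do not span a square, then $e$ and $\iota f$ do. Let $g$ be
its label. The cosets belonging to $e$ and $f$ are $gQ_l$ and $\iota gQ_k$.
These are disjoint because $\iota\notin Q_kQ_l$, so the hyperplanes do not
cross.
\end{proof}

Let $X'$ be a component of the fibre product $\hat X\times_YY'$, with
projections
\[
\varpi:X'\to\hat X,\qquad\psi:X'\to Y'.
\]
It is a compact cube complex, and $\varpi$ is an isomorphism on each cube. A
vertex of $X'$, or of its universal cover, is a \emph{branch vertex} if its
image under $\psi$ is one. At other vertices $\varpi$ is an isomorphism of
links. At a branch vertex, the link below is the join of a $4$-cycle of
colours $k$ and $l$ with another complex, and the link above is obtained by
replacing this $4$-cycle by its connected double cover. This gives the
following lifting property.
\begin{enumerate}
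\item[(L)] Let $e$ and $f$ be edges at a vertex $x$. Suppose that $x$ is not
a branch vertex, or that $e$ has colour outside $\{k,l\}$. If
$\varpi e=\varpi f$, then $e=f$. If $\varpi e$ and $\varpi f$ span a square,
so do $e$ and $f$.
\end{enumerate}

\begin{lemma}\label{lem:stage}
The complex $X'$, with the map $\xi\circ\varpi$, is a branched torus of
stage $m$.
\end{lemma}

\begin{proof}
For $i<m$, pull back $U_{P_i}$ and $z_{P_i}$. Give the edges of $Y$ length
$h$. The open disc of radius $h/3$ about a point of $S$ has the centred
coordinate $w=(\xi_k,\xi_l)-a$, where both components of $a$ have level $m$.
Each component of its preimage in $Y'$ is a disc, on which we choose a
coordinate $z$ with $z^2=w$. Let $U_{P_m}$ be the preimage under $\psi$ of
all these discs, and put $z_{P_m}=z\circ\psi$.

By (C2), $\xi_k$ and $\xi_l$ belong to the coordinate system (B3) of
$\hat X$ at each point of $\varpi(U_{P_m})$. The fibre product replaces them
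by $z_{P_m}$. Away from the zero set of $z_{P_m}$, the map $\varpi$ is a
local homeomorphism. So $X'$ is a closed smooth manifold satisfying
(B1)--(B3), (C1) and (C2).

For (C3), let $e$ and $f$ be distinct edges at a vertex $x$. Note that
$\psi$ maps each hyperplane of colour $k$ or $l$ into a hyperplane of $Y'$.

Suppose that $\varpi e=\varpi f$. By (L), $x$ is a branch vertex, the common
colour is $k$ or $l$, and $\psi f=\iota\psi e$. The hyperplanes of $e$ and
$f$ are distinct by Lemma \ref{lem:Y}(i). They have the same colour, so they
do not cross.

Suppose that $\varpi e\neq\varpi f$. The hyperplanes are distinct by (C3)
for $\hat X$. If they cross, then $\varpi e$ and $\varpi f$ span a square.
By (L), so do $e$ and $f$, unless $x$ is a branch vertex and the two colours
are $k$ and $l$. In that case $\psi e$ and $\psi f$ span a square by Lemma
\ref{lem:Y}(ii), and therefore so do $e$ and $f$.
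\end{proof}

\subsection{Images of Geodesics}
We also write $\varpi$ for a lift $\widetilde X'\to\widetilde X$.

\begin{lemma}\label{lem:fold}
Let $\gamma$ be a geodesic in $\widetilde X'$. Suppose that no interior
vertex of $\gamma$ is a branch vertex, or that $\gamma$ has no edge of
colour $k$ or $l$. Then $\varpi\gamma$ is a geodesic.
\end{lemma}

\begin{proof}
Otherwise, let $e_0\cdots e_j$ be a shortest subpath whose image is not a
geodesic. By (F1), $\varpi e_0$ and $\varpi e_j$ lie in one hyperplane, and
the image of $e_1\cdots e_{j-1}$ is a geodesic with no edge in it. By (F2),
this image is the side of a strip of squares from $\varpi e_0$ to
$\varpi e_j$.

Starting from $e_0$, lift the squares one at a time along
$e_1\cdots e_{j-1}$. Under either hypothesis, (L) applies at each step. The
last rung of the lifted strip has a common vertex with $e_j$ and the same
image, so it equals $e_j$ by (L). Thus $e_0$ and $e_j$ lie in one
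hyperplane, which contradicts (F1).
\end{proof}

\begin{lemma}\label{lem:third}
Every geodesic of length $D=3R$ in $\widetilde X'$ has a subpath of length
$R$ whose image under $\varpi$ is a geodesic.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be branch vertices of the geodesic with no branch vertex
strictly between them, and let $\gamma$ be the subpath joining them. The
points $\phi(x)$ and $\phi(y)$ of $S$ are at distance at most $D$, so they
are equal by Lemma \ref{lem:select}(i).

By Lemma \ref{lem:fold}, $\varpi\gamma$ is a geodesic. By ($*$), the closed
paths $\phi_k\gamma$ and $\phi_l\gamma$ have no backtracking. They are
shorter than the girth, so they are constant. Hence $\gamma$ has no edge of
colour $k$ or $l$. All its vertices are then branch vertices, and $\gamma$
is a single edge.

It follows that the branch vertices of the given geodesic, if there are any,
form one subpath with no edge of colour $k$ or $l$. This subpath and the
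parts before and after it each satisfy a hypothesis of Lemma \ref{lem:fold}.
One of the three has length at least $R$.
\end{proof}

\subsection{Grids}
\begin{proof}[Proof of Proposition \ref{prop:induction}]
Put $X_m=X'$ and $R_m=D\Lambda$. Suppose that there is an $R_m$-grid in
$\widetilde X'$ all of whose squares have type among $P_1,\dots,P_m$. Let
$\alpha$ be its bottom row and $\beta$ its left column. No colour occurs in
both $\alpha$ and $\beta$.

Take any subpaths of $\alpha$ and $\beta$ of length $D$. By Lemma
\ref{lem:third}, they contain subpaths of length $R$ whose images are
geodesics. The part of the grid spanned by these is mapped by $\varpi$ to an
$R$-grid in $\widetilde X$. By the inductive hypothesis it contains a square
of type $P_i$ with $i\geq m$, and so of type $P_m=\{k,l\}$. After
transposing the grid if necessary, we conclude that every subpath of
$\alpha$ of length $D$ has an edge of colour $k$, and every subpath of
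$\beta$ of length $D$ has an edge of colour $l$.

In particular, $\phi_l$ is constant on each row and $\phi_k$ is constant on
each column. The paths $\phi_k\alpha$ and $\phi_l\beta$ have length at least
$\Lambda$, once the collapsed edges are omitted.

We claim that they have no backtracking. Suppose that two successive edges
of colour $k$ in $\alpha$ have the same image under $\phi_k$. They lie in a
subpath of length at most $D+1$. By ($*$), the parallel subpath in each row
has an image in $\widetilde X$ which is not a geodesic. By Lemma
\ref{lem:fold}, every row therefore contains a branch vertex, and so $\xi_l$
has level $m$ on every row. But $\beta$ has an edge of colour $l$, and two
values of level $m$ cannot differ by $h$. This proves the claim for
$\alpha$, and the argument for $\beta$ is the same.

By Lemma \ref{lem:select}(ii), there is $(u,v)\in S$ with $u$ interior to
$\phi_k\alpha$ and $v$ interior to $\phi_l\beta$. Consider the two
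successive edges of colour $k$ in $\alpha$ whose images meet at $u$, and the
two successive edges of colour $l$ in $\beta$ whose images meet at $v$. The
possibly degenerate rectangle of the grid lying between them is mapped by
$\psi$ to a single branch vertex of $Y'$. The strips along its four sides
are collapsed to four edges at that vertex. The four squares at its corners
then give a closed lift of the $4$-cycle which is the link of $(u,v)$. This
is impossible, because the link of a branch vertex is the connected double
cover of that cycle.
\end{proof}

Now take $M=X_N$. There is no pair $P_i$ with $i>N$, so Proposition
\ref{prop:induction} says that $\widetilde M$ has no $R_N$-grid. By (F3),
its $1$-skeleton is hyperbolic. The group $\pi_1M$ acts on it properly and
cocompactly, and is therefore word-hyperbolic. Together with Theorem
\ref{thm:immersion}, this proves Theorem \ref{thm:main}.

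\begin{thebibliography}{99}

\bibitem{as}
N.~Alon and J.~H. Spencer.
\newblock {\em The Probabilistic Method}.
\newblock Third edition, Wiley, 2008.

\bibitem{brady}
N.~Brady.
\newblock Branched coverings of cubical complexes and subgroups of
hyperbolic groups.
\newblock {\em J. London Math. Soc.}, 60:461--480, 1999.

\bibitem{bh}
M.~R. Bridson and A.~Haefliger.
\newblock {\em Metric Spaces of Non-Positive Curvature}.
\newblock Springer, 1999.

\bibitem{chepoi}
V.~Chepoi, F.~Dragan, B.~Estellon, M.~Habib, and Y.~Vax\`es.
\newblock Diameters, centers, and approximating trees of
$\delta$-hyperbolic geodesic spaces and graphs.
\newblock In {\em Proc. 24th Symposium on Computational Geometry}, pages
59--68. ACM, 2008.

\bibitem{chernkuiper}
S.~S. Chern and N.~H. Kuiper.
\newblock Some theorems on the isometric imbedding of compact Riemann
manifolds in Euclidean space.
\newblock {\em Ann. of Math.}, 56:422--430, 1952.

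\bibitem{el}
P.~Erd\H{o}s and L.~Lov\'asz.
\newblock Problems and results on 3-chromatic hypergraphs and some related
questions.
\newblock In {\em Infinite and Finite Sets}, pages 609--627.
North-Holland, 1975.

\bibitem{floritzheng}
L.~A. Florit and F.~Zheng.
\newblock On nonpositively curved Euclidean submanifolds: splitting results.
\newblock {\em Comment. Math. Helv.}, 74:53--62, 1999.

\bibitem{genevois}
A.~Genevois.
\newblock Hyperbolicities in CAT(0) cube complexes.
\newblock {\em Enseign. Math.}, 65:33--100, 2019.

\bibitem{pdr}
M.~Gromov.
\newblock {\em Partial Differential Relations}.
\newblock Springer, 1986.

\bibitem{gromov}
M.~Gromov.
\newblock Hyperbolic groups.
\newblock In {\em Essays in Group Theory}, pages 75--263. Springer, 1987.

\bibitem{guimaraes}
F.~Guimar\~aes.
\newblock A proper real analytic isometric embedding of $\mathbb H^2$ into
$\R^4$ and smooth isometric immersions of $\mathbb H^n$ into $\R^{2n}$.
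\newblock arXiv:2612.45043, 2026.

\bibitem{guenther}
M.~G\"unther.
\newblock Zum Einbettungssatz von J.~Nash.
\newblock {\em Math. Nachr.}, 144:165--187, 1989.

\bibitem{hw}
F.~Haglund and D.~T. Wise.
\newblock Special cube complexes.
\newblock {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{hirzebruch}
F.~Hirzebruch.
\newblock Some problems on differentiable and complex manifolds.
\newblock {\em Ann. of Math.}, 60:213--236, 1954.

\bibitem{kotschick}
D.~Kotschick.
\newblock Updates on Hirzebruch's 1954 problem list.
\newblock arXiv:1305.4623, 2013.

\bibitem{nash}
J.~Nash.
\newblock The imbedding problem for Riemannian manifolds.
\newblock {\em Ann. of Math.}, 63:20--63, 1956.

\bibitem{openai}
OpenAI.
\newblock Smooth isometric immersions of closed surfaces into Euclidean
four-space.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{otsuki}
T.~Otsuki.
\newblock On the existence of solutions of a system of quadratic equations
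and its geometrical application.
\newblock {\em Proc. Japan Acad.}, 29:99--100, 1953.

\bibitem{rozendorn}
\`E.~R. Rozendorn.
\newblock On complete surfaces of negative curvature $K\leq-1$ in the
Euclidean spaces $E_3$ and $E_4$.
\newblock {\em Mat. Sb.}, 58:453--478, 1962.

\bibitem{sageev}
M.~Sageev.
\newblock Ends of group pairs and non-positively curved cube complexes.
\newblock {\em Proc. London Math. Soc.}, 71:585--617, 1995.

\bibitem{tompkins}
C.~Tompkins.
\newblock Isometric embedding of flat manifolds in Euclidean space.
\newblock {\em Duke Math. J.}, 5:58--61, 1939.

\end{thebibliography}
\end{document}
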